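\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbf C}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bO}{\mathbf O}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
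\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}

\title[The Arthur--Ramanujan conjecture for metaplectic groups]{The Arthur--Ramanujan conjecture for metaplectic groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Arthur--Ramanujan conjecture for Brylinski--Deligne covers of split reductive groups over global function fields, at arbitrary level and in every characteristic. Namely, the Satake parameters of a genuine representation in the $L^2$ automorphic spectrum are of Arthur type, for a single nilpotent orbit of the metaplectic dual group. The main geometric step shows that the Betti numbers of Hecke functors grow polynomially in the highest weight. We obtain it by lifting to characteristic zero and counting Schlesinger transformations of connections.
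\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Arthur--Ramanujan conjecture}
Arthur's conjectures \cite{Ar} measure the failure of an automorphic representation to be tempered by a nilpotent orbit of the dual group.

Let $G$ be a split reductive group over a global field $F$, with dual group $\check G$. Let $\bO\subset\check\fg$ be a nilpotent orbit, with $\mathfrak{sl}_2$-triple $(e,h,f)$, and let $v$ be a place whose residue field has $q_v$ elements. A semisimple element of $\check G$ is \emph{of Arthur type $\bO$} at $v$ if it is conjugate to
\begin{equation}\label{type}
s_0\cdot q_v^{h/2},
\end{equation}
where $s_0$ centralizes the triple and lies in a compact subgroup. The Arthur--Ramanujan conjecture predicts that all the Satake parameters of a representation in the $L^2$ automorphic spectrum are of Arthur type $\bO$, for one orbit $\bO$. The tempered case is $\bO=0$.

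Over function fields, the conjecture for $GL_r$ is due to Drinfeld and L.~Lafforgue \cite{LL}. Generic cusp forms on classical groups were treated by Lomel\'\i\ \cite{Lo}. Results for general groups under additional hypotheses were obtained by Sawin--Templier \cite{ST} and Ciubotaru--Harris \cite{CH}. Recently, Gaitsgory, V.~Lafforgue and Raskin \cite{GLR2} deduced the conjecture for everywhere unramified cusp forms from the geometric Langlands equivalence, and the preprint \cite{OA} treats cusp forms of arbitrary level on split semisimple groups. All of these results concern linear groups.

\subsection{Metaplectic groups}
Let $F$ be a function field with constant field $\mathbf F_q$, and let $n$ divide $q-1$. A Brylinski--Deligne extension \cite{BD} of $G$ gives a central extension
\[
1\to\mu_n(F)\to\widetilde G\to G(\mathbf A_F)\to1,
\]
split over $G(F)$. Examples are the $n$-fold metaplectic covers of the simply connected groups and the Kazhdan--Patterson covers of $GL_r$. Fix an injective character $\zeta$ of $\mu_n(F)$. A function or representation is \emph{genuine} if $\mu_n(F)$ acts on it by $\zeta$. Write $L^2_\zeta$ for the genuine part of $L^2(G(F)\backslash\widetilde G)$.

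From now on $\check G$ denotes the metaplectic dual group \cite{FL,We}, in which the Satake parameters of genuine representations lie. The problem of extending Arthur's conjectures to $\widetilde G$ was raised by Gan--Gao \cite{GG}; see also \cite{Le}. Results in this direction have relied on a transfer to a linear group, as in \cite{FK,GI}, which is available only in special cases. Zhao \cite{Z}, following V.~Lafforgue \cite{VL}, attached Langlands parameters to genuine cusp forms. That construction does not determine the weights of a reducible parameter.

We prove the conjecture for all of these covers.

\begin{theorem}[see Theorem \ref{main}]\label{intro main}
Let $\pi$ be an irreducible unitary representation of $\widetilde G$ which is weakly contained in $L^2_\zeta$. There is a unique nilpotent orbit $\bO\subset\check\fg$ such that the Satake parameter of $\pi$ is of Arthur type $\bO$ at every place where $\pi$ is unramified.
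\end{theorem}

The theorem applies to the cuspidal, residual and continuous spectrum. It gives the following form of the Ramanujan conjecture.

\begin{corollary}[see Corollary \ref{tempered}]
If $\pi$ is tempered at one unramified place, then it is tempered at every unramified place. The same conclusion holds if, at one unramified place $v$, the Satake parameter does not have the eigenvalue $q_v$ on $\check\fg$.
\end{corollary}

\begin{remark}
For $n=1$ we recover the bounds on Hecke eigenvalues in \cite{GLR2,OA}. Our proof uses neither these works, nor shtukas, nor the geometric Langlands equivalence. We do not construct global Arthur parameters, and we make no assertion about ramified local components.
\end{remark}

\subsection{Growth of Hecke functors}
A matrix coefficient of a Hecke operator is the trace of Frobenius on a stalk of $H_{V_\lambda}\delta_x$. Here $H_{V_\lambda}$ is the Hecke functor of highest weight $\lambda$, and $\delta_x$ is the delta sheaf at a $G$-bundle with level structure. As in \cite{ST}, such a trace can be bounded by weights and Betti numbers. An exponential bound on the Betti numbers loses a constant factor in the Hecke eigenvalues, which \cite{ST} removes by assuming base change. The key step in our approach is that the growth is in fact polynomial.

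\begin{theorem}[see Theorem \ref{growth}]
Let $x,y$ be $G$-bundles with sufficiently deep level structure. The total dimension of the stalks at $y$ of the perverse cohomology sheaves of $H_{V_\lambda}\delta_x$ is bounded by a polynomial in $|\lambda|$.
\end{theorem}

Using Sawin's complexity \cite{Sa}, we reduce to the Euler characteristics of certain affine varieties in characteristic zero. (Nearby cycles are also used in \cite{GR} to compare automorphic sheaves in the two characteristics.) As in \cite{Si}, these Euler characteristics count the zeros of a logarithmic form. The varieties have unbounded dimension, but each zero is determined by two connections related by a Schlesinger transformation \cite{JM}, together with its value at a point. These data vary in a fixed variety, where B\'ezout's theorem applies.

\subsection{Lefschetz operators}
The weights are controlled by the first Chern class of the determinant line bundle. Fix a self-dual representation $V$ of $\check G$. The hard Lefschetz theorem yields Serre subcategories $\cS_0\supset\cS_1\supset\cdots$ of perverse sheaves with two properties.
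\begin{enumerate}
\item Modulo $\cS_{a+1}$, the functor $H_V$ has perverse amplitude at most $a$ (Proposition \ref{amplitude}).
\item The trace functions of $\cS_{a+1}$ only involve Satake parameters $s$ for which some $e\in\check\fg$ satisfies $\Ad(s)e=q_ve$ and $e^{a+1}\ne0$ on $V$ (Proposition \ref{annihilator}).
\end{enumerate}

This is an elementary substitute for the filtration by singular support of \cite{AG,GLR1}. The relation between Lefschetz operators and nilpotent elements of $\check\fg$ goes back to \cite{Ar,Gi}. For $D$-modules, the exactness of Hecke functors on the tempered quotient and the independence of the point of the curve are due to F\ae rgeman--Raskin \cite{FR1,FR2}. Our de-equivariantization follows \cite{AB,BF}.

\section{Constructible side}

Let $X$ be the smooth projective curve over $k=\mathbf F_q$ with function field $F$. We fix an isomorphism $\Ql\cong\bC$ and use it to measure weights. Sheaves are taken over $\bar k$ unless a Weil structure is mentioned. We regard $G$ as a group over $\bZ$, with Borel subgroup $B$ and maximal torus $T$, and fix a closed embedding $\rho:G\to SL_m$. The vector bundle associated with a $G$-bundle $E$ is denoted by $E_\rho$.

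\subsection{Twisted sheaves and Hecke functors}
Choose a dense open $X^\circ\subset X$ and a model of the Brylinski--Deligne extension over it. For $v\in X^\circ$ this splits the cover over $K_v=G(\cO_v)$. A representation is \emph{unramified at $v$} if $v\in X^\circ$ and it has a nonzero $K_v$-fixed vector.

Let $N$ be an effective divisor with $X\setminus N\subset X^\circ$, and let $K_N$ be the principal congruence subgroup. Let $Y$ be the stack of $G$-bundles on $X$ trivialized along $N$. The Hecke stack of modifications at a point of $X\setminus N$ has two projections $p_1,p_2$ to $Y$, and it maps to the local Hecke stack $L^+G\backslash LG/L^+G$.

We use the twisted geometric Satake equivalence in the form proved in \cite{Z}, which builds on \cite{FL,Re,GL}. The parity assertion goes back to \cite{Lu}.

\begin{theorem}[\cite{Z}]\label{satake}
\leavevmode
\begin{enumerate}
\item There is a $\mu_n$-gerbe $\mathcal G$ on $Y$ such that the trace functions of $(\mathcal G,\zeta)$-twisted Weil sheaves are genuine functions on $G(F)\backslash\widetilde G/K_N$. The ratio of $p_1^*\mathcal G$ and $p_2^*\mathcal G$ comes from a gerbe on the local Hecke stack.
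\item \'Etale locally on $X\setminus N$, there is a monoidal functor $V\mapsto\IC_V$ from $\mathrm{Rep}(\check G)$ to twisted sheaves on the local Hecke stack, under convolution. Its values are universally locally acyclic over the curve. At each point it is an equivalence onto the twisted perverse sheaves, and it sends $V_\lambda$ to the intersection complex of a rank one twisted local system on the orbit $\lambda$. For irreducible $V,W$, the flip of $V\otimes W$ goes to a scalar multiple of the fusion commutativity constraint.
\item The cohomology sheaves of $\IC_{V_\lambda}$ lie in degrees of one parity. Its compactly supported cohomology on the semi-infinite orbit $S_\mu$ lies in one degree, and has the dimension of the $\mu$-weight space of $V_\lambda$.
\item At a closed point $v$, the sheaves $\IC_V$ have Weil structures over the residue field, pure of weight zero and compatible with the monoidal functor.
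\end{enumerate}
\end{theorem}

Part (4) amounts to a choice of splitting of the local $L$-group. Two choices differ by a compact central element of $\check G$, so they give the same notion of Arthur type.

Sheaves on $Y$ will always be twisted. For a geometric point $v$ of $X\setminus N$ we have the Hecke functor
\[
H_V\cF=H_{V,v}\cF=p_{2!}(p_1^*\cF\otimes\IC_V),\qquad H_VH_W\cong H_{V\otimes W}.
\]
Call a perverse sheaf \emph{arithmetic} if each of its simple subquotients has a pure Weil structure over a finite extension of $k$. This class is preserved by the functors $\pH^iH_V$, and all perverse sheaves on $Y$ below belong to it.

The restriction of $H_V\cF$ to a quasi-compact open set depends only on the restriction of $\cF$ to another one, where $\cF$ has finite length. We may therefore argue by reduction to simple subquotients, although $Y$ is not quasi-compact.

\subsection{Satake parameters}\label{parameters}
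Let $\mathcal H_v$ be the genuine spherical Hecke algebra at a closed point $v$. The trace functions of the $\IC_V$ give the Satake isomorphism
\[
\cO(\check G)^{\check G}\cong\mathcal H_v,\qquad \chi\mapsto T_\chi .
\]
Let $\chi_\lambda$ and $\chi_{\lambda^*}$ be the characters of $V_\lambda$ and $V_\lambda^*$. On pure perverse sheaves of weight zero, Verdier duality conjugates the trace function. Applying duality and inversion to $\IC_{V_\lambda}$, we get
\begin{equation}\label{adjoint}
T_{\chi_\lambda}^*=u_\lambda T_{\chi_{\lambda^*}},\qquad |u_\lambda|=1 .
\end{equation}

Let $v_1,\dots,v_d$ be the geometric points above $v$. Put $\check H=\check G^d$ and ${}^LH=\check H\rtimes\langle\sigma\rangle$, where $\sigma$ is the cyclic shift of order $d$. Composing Hecke functors at the $v_i$ defines $H_W$ for $W\in\mathrm{Rep}(\check H)$. Frobenius permutes the $v_i$ cyclically. Hence for $W\in\mathrm{Rep}({}^LH)$ the functor $H_W$ acts on Weil sheaves over $k$, and it acts on their trace functions by $T_{\chi_W}$, where
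\[
\chi_W(s)=\tr(\mathbf s,W),\qquad \mathbf s=(s,1,\dots,1)\sigma .
\]
In particular $W=V_\lambda^{\boxtimes d}$ gives $T_{\chi_\lambda}$.

\subsection{Lefschetz operators}
Let $\cL_{\det}$ be the line bundle on $Y$ with fibre $\det R\Gamma(X,E_\rho)$. The ratio $p_2^*\cL_{\det}\otimes p_1^*\cL_{\det}^{-1}$ is the relative determinant of two lattices, so it comes from the local Hecke stack. Its first Chern class defines a map
\[
c_V:\IC_V\to\IC_V[2](1),
\]
and thus a natural transformation of Hecke functors. We omit the Tate twist for the rest of this section.

\begin{lemma}\label{lefschetz}
\leavevmode
\begin{enumerate}
\item The map $c_V$ is natural in $V$, and $c_{V\otimes W}=c_V*1+1*c_W$.
\item The flip $V\otimes W\cong W\otimes V$ carries $c_V*1$ to $1*c_V$.
\item Let $\cF$ be simple. Then $H_V\cF\cong\bigoplus_i\pH^i(H_V\cF)[-i]$, each $\pH^i(H_V\cF)$ is semisimple, and $c_V^i:\pH^{-i}(H_V\cF)\to\pH^i(H_V\cF)$ is an isomorphism.
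\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because the relative determinant is multiplicative under composition of modifications.

For (2), let a point $v'$ move near $v$. The complexes $\IC_{V,v'}*\IC_{W,v}$ and $\IC_{W,v}*\IC_{V,v'}$ are locally acyclic over the curve of $v'$. For $v'\neq v$ they are tautologically identified, compatibly with the Chern class of the modification at $v'$. The nearby cycles of this identification give the fusion constraint, which therefore has the asserted property. The scalars in Theorem \ref{satake}(2) do not affect it.

For (3), the relative determinant or its inverse is ample relative to $p_2$. Over a chart of the target on which $\mathcal G$ is trivial, $p_1^*\cF\otimes\IC_V$ is an ordinary pure perverse sheaf. Semisimplicity and hard Lefschetz follow from \cite[5.3.8, 5.4.10]{BBD}; see \cite{Su} for stacks. Hard Lefschetz formally implies the splitting on all of $Y$ \cite{De}.
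\end{proof}

\subsection{Perverse amplitude}\label{filtration}
Fix a representation $V$ of $\check G$ with a perfect invariant pairing $V\otimes V\to\bC$. The pairing gives the counit $\varepsilon_0:H_VH_V\to\mathrm{id}$ of an adjunction of $H_V$ with itself. For $a\ge0$ put
\[
\varepsilon_a(\cF)=\varepsilon_0\circ(c_V^a*1):H_VH_V\cF[-2a]\longrightarrow\cF .
\]
A simple perverse sheaf $\cF$ is \emph{$a$-split} if $\pH^0(\varepsilon_a(\cF))\neq0$. By Lemma \ref{lefschetz}(3), this holds if and only if $\varepsilon_a(\cF)$ has a section. Let $\cS_a$ be the category of perverse sheaves all of whose simple subquotients are $a$-split.

\begin{lemma}\label{serre}
\leavevmode
\begin{enumerate}
\item The category $\cS_a$ does not depend on the point $v$ of $X\setminus N$.
\item We have $\cS_{a+1}\subset\cS_a$.
\item The category $\cS_a$ is stable under all the functors $\pH^iH_{W,v}$.
\end{enumerate}
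\end{lemma}
\begin{proof}
(1) Let $\cF$ be simple. Let $X'$ be a connected curve, \'etale over $X\setminus N$, on which Theorem \ref{satake}(2) applies. The maps $\varepsilon_a(\cF)$ for $v\in X'$ are the fibres of one morphism of complexes on $Y\times X'$, with target $\cF\boxtimes\Ql$. Both complexes are locally acyclic over $X'$, since the Hecke stack is locally a product and $p_2$ is proper on the support.

The perverse sheaf $\cF\boxtimes\Ql[1]$ is simple, so the induced map on $\pH^1$ is either zero or surjective. Restriction to a fibre agrees with nearby cycles, which are $t$-exact. Hence $\cF$ is $a$-split at every point of $X'$ or at none. As $X\setminus N$ is connected, (1) follows.

(2) The map $\varepsilon_{a+1}$ factors through $\varepsilon_a$.

(3) Let $\cF$ be simple and $a$-split. By Lemma \ref{lefschetz}(2), the flip identifies $\varepsilon_a(H_W\cF)$ with $H_W(\varepsilon_a(\cF))$, which has a section. Since $\varepsilon_a$ is a natural transformation, it has a section on every direct summand of $H_W\cF$.
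\end{proof}

\begin{proposition}\label{amplitude}
For every perverse sheaf $\cF$ and all $|i|>a$, we have $\pH^i(H_V\cF)\in\cS_{a+1}$.
\end{proposition}
\begin{proof}
We use descending induction on $a$. For large $a$ these sheaves vanish. Assume the assertion for some $a\ge1$. By Lemma \ref{serre}(2) and hard Lefschetz, it suffices to show the following: if $\cF$ is simple, then every simple summand $\cF'$ of $\pH^{-a}(H_V\cF)$ lies in $\cS_a$. We may assume $\cF'\notin\cS_{a+1}$.

Let $\iota:\cF'[a]\to H_V\cF$ be the inclusion of the summand. Consider its adjoint
\[
\iota'=\varepsilon_0\circ H_V(\iota):\ H_V\cF'[a]\cong\bigoplus_j\pH^j(H_V\cF')[a-j]\longrightarrow\cF .
\]
The components with $j<a$ vanish for degree reasons. Suppose that the component with $j=a$ vanishes as well. Then $\iota'$ factors through the sum $A$ of the terms with $j>a$, whose perverse cohomology lies in $\cS_{a+1}$ by induction. Thus $\iota$ factors through $H_VA$, which has the same property by Lemma \ref{serre}(3). But $\pH^{-a}(\iota)$ is injective, contradicting $\cF'\notin\cS_{a+1}$.

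Hence $\iota'$ induces a nonzero map $\pH^a(H_V\cF')\to\cF$. By hard Lefschetz for $\cF'$, the map
\[
\iota'\circ c_V^a=\varepsilon_a(\cF)\circ H_V(\iota)[-2a]
\]
is nonzero on $\pH^0$. So $\cF$ is $a$-split, and $\cF'\in\cS_a$ by Lemma \ref{serre}(3).
\end{proof}

Iterating the proposition and using Lemma \ref{serre}, we obtain:

\begin{corollary}\label{iterate}
Let $V_\lambda$ be a summand of $V^{\otimes r}$, and let $W=V_\lambda^{\boxtimes d}$ act at a closed point of degree $d$. Then $\pH^i(H_W\cF)\in\cS_{a+1}$ for every perverse sheaf $\cF$ and all $i>rda$.
\end{corollary}

\section{Spectral side}

We fix a closed point $v$ of $X\setminus N$ and keep the notation of Sections \ref{parameters} and \ref{filtration}. Put $\check\fh=\check\fg^d$, and let $R=\cO(\check\fh)$, graded by degree.

\subsection{De-equivariantized stalks}
Fix $y\in Y(k)$ and a trivialization of $\mathcal G$ at $y$. For a complex $\cF$ on $Y$ put
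\[
\cM(\cF)=\bigoplus_W H^*\bigl((H_W\cF)_y\bigr)\otimes W^*,
\]
where $W$ runs over the irreducible representations of $\check H$. This is a rational representation of $\check H$. For $W\in\mathrm{Rep}(\check H)$ we have isomorphisms
\begin{equation}\label{deeq}
(\cM(\cF)\otimes W)^{\check H}\cong H^*\bigl((H_W\cF)_y\bigr),\qquad
\cM(H_W\cF)\cong\cM(\cF)\otimes W .
\end{equation}
They are natural in $\cF$ and $W$, and the second is compatible with tensor products.

\begin{lemma}\label{module}
The space $\cM(\cF)$ is an $\check H$-equivariant $R$-module, functorially in $\cF$, with the following properties.
\begin{enumerate}
\item The second isomorphism in \eqref{deeq} is $R$-linear.
\item The map $c_W$ acts on $\cM(\cF)\otimes W$ as the tautological element of $R\otimes\check\fh$.
\item If $\cF$ is a Weil sheaf, then $\Fr\circ b=q^j\sigma(b)\circ\Fr$ on $\cM(\cF)$ for all $b\in R$ of degree $j$.
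\end{enumerate}
\end{lemma}
\begin{proof}
Here $c_W$ is the sum of the Chern classes at $v_1,\dots,v_d$. Let $\eta_W$ be the endomorphism $\cM(c_W)$ of $\cM(\cF)\otimes W$. Consider
\[
\cM(H_WH_{W'}\cF)\cong\cM(\cF)\otimes W\otimes W' .
\]
By naturality, $1*c_{W'}$ acts as $\eta_{W'}$ on the first and third factors. By Lemma \ref{lefschetz}(2), $c_W*1$ acts as $\eta_W$ on the first and second. These two operators commute. Hence the matrix entries of all the $\eta_W$ generate a commutative algebra $A$ of endomorphisms of $\cM(\cF)$.

By Lemma \ref{lefschetz}(1), the $\eta_W$ form a tensor derivation of the fibre functor $W\mapsto A\otimes W$. So they come from an element of $A\otimes\check\fh$, which is $\check H$-invariant. This element defines the homomorphism $R\to A$ and gives (2). The description of $c_W*1$ above gives (1). Part (3) holds because $c_W:\IC_W\to\IC_W[2](1)$ commutes with Frobenius.
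\end{proof}

\subsection{Annihilators in the Hecke algebra}
We use the localization theorem \cite[Theorem 3.3]{EG} in the following form. Let a complex linear algebraic group $\Gamma$ act on a variety $Z'$, and let $Z\subset Z'$ be a closed invariant subset containing the fixed points of a semisimple element of $\Gamma$. Then pushforward from $Z$ to $Z'$, on complexified Grothendieck groups of equivariant coherent sheaves, is surjective after localization at the conjugacy class of that element.

\begin{proposition}\label{annihilator}
Let $s\in\check G$ be semisimple and let $a\geq0$. Suppose that
\begin{equation}\label{hyp}
e^{a+1}=0\text{ on }V\quad\text{for every }e\in\check\fg\text{ with }\Ad(s)e=q_ve .
\end{equation}
Then there is $\kappa\in\cO(\check G)^{\check G}$, independent of $N$, such that $\kappa(s)\neq0$ and $T_\kappa\in\mathcal H_v$ annihilates the trace function of every Weil sheaf in $\cS_{a+1}$.
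\end{proposition}
\begin{proof}
Write a point of $\check\fh$ as $(e_1,\dots,e_d)$. Let $J\subset R$ be the ideal generated by the matrix entries of all the $e_i^{a+1}$ on $V$. Let $\Gamma={}^LH\times\mathbb G_m$, where $\mathbb G_m$ acts on $R$ through the grading. Since $\mathbf s^d=(s,\dots,s)$, a fixed point of $(\mathbf s,q)$ satisfies $\Ad(s)e_i=q_ve_i$ for all $i$. By \eqref{hyp}, it lies in the zero set of $J$.

By the localization theorem, there is a finitely generated $\Gamma$-equivariant $R/J$-module $Q$ whose class in the representation ring of $\Gamma$ does not vanish at $(\mathbf s,q)$. Let $P_\bullet$ be its minimal free resolution over $R$. Write $P_i=\bigoplus_jR\otimes W_{ij}$, with $W_{ij}\in\mathrm{Rep}({}^LH)$ placed in degree $j$, and put
\[
\kappa=\sum_{i,j}(-1)^iq^j\chi_{W_{ij}} .
\]
Then $\kappa(s)\neq0$.

It suffices to treat a simple Weil sheaf $\cF\in\cS_{a+1}$. It is geometrically semisimple, so $\varepsilon_{a+1}(\cF)$, formed at $v_1$, has a section. Apply $\cM$ to this map and to its section. By Lemma \ref{module}(1) and (2), the identity of $\cM(\cF)$ is a finite sum $\sum b_i\phi_i$, with $b_i\in J$ and with each $\phi_i$ an $R$-linear endomorphism. Since $J$ kills $Q$, it follows that $\operatorname{Tor}^R_*(\cM(\cF),Q)=0$.

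Thus the finite complex $(\cM(\cF)\otimes_RP_\bullet)^{\check H}$ is exact. By \eqref{deeq} and Lemma \ref{module}(3), it is a complex of Frobenius modules whose $i$-th term is
\[
\bigoplus_jH^*\bigl((H_{W_{ij}}\cF)_y\bigr)[-2j](-j).
\]
The alternating sum of the traces is therefore zero. This sum is the value at $y$ of $T_\kappa$ applied to the trace function of $\cF$, and $y$ was arbitrary.
\end{proof}

\section{Growth of Hecke functors}

\subsection{Rigid points}
Call a point $E$ of $Y$ \emph{rigid} if the extreme Harder--Narasimhan slopes of $E_\rho$ satisfy
\begin{equation}\label{rigid}
\mu_{\max}(E_\rho)-\mu_{\min}(E_\rho)<\deg N .
\end{equation}
This is an open condition. It implies $\operatorname{Hom}(E_\rho,E_\rho(-N))=0$, so the rigid locus is an algebraic space. A rigid point $x$ is an affine immersion of a point into $Y$. Hence $\delta_x=x_!\Ql$ is perverse.

Let $D=w_1+\dots+w_d$ be a sum of distinct geometric points of $X\setminus N$. As before, a representation $W$ of $\check G^d$ gives a Hecke functor $H_W$ at $D$.

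\begin{theorem}\label{growth}
Let $x,y\in Y(\bar k)$ be rigid. There is a constant $C$ such that, for every irreducible representation $W$ of $\check G^d$, of highest weight $\lambda$,
\[
\sum_i\dim H^*\bigl(\pH^i(H_W\delta_x)_y\bigr)\le C(1+|\lambda|)^C .
\]
\end{theorem}

Sections \ref{complexity}--\ref{lifting} reduce the theorem to Euler characteristics in characteristic zero. Sections \ref{log} and \ref{connections} express these in terms of connections, and Section \ref{counting} completes the proof.

\subsection{Complexity}\label{complexity}
Let $A$ be a constructible complex on $\mathbb A^M$ over an algebraically closed field. Let $\emptyset=L_{-1}\subset L_0\subset\dots\subset L_M$ be a generic flag of affine subspaces. Put
\[
b(A)=\max_j\dim H^*_c(L_j,A),\qquad
\gamma(A)=\sum_{j=0}^M(-1)^{M-j}\chi_c(L_j\setminus L_{j-1},A).
\]
The number $b(A)$ is the complexity of \cite{Sa}. By \cite[Theorem 1.1]{Sa},
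\begin{equation}\label{sawin}
\dim H^*(A_y)\ll b(A),\qquad b(\Psi A)\ll b(A).
\end{equation}
Here $y$ is a fixed point of $\mathbb A^M$, $\Psi$ denotes nearby cycles over a strictly henselian discrete valuation ring, and the implied constants do not depend on $A$.

\begin{lemma}\label{gamma}
If $A$ is perverse, every term of $\gamma(A)$ is nonnegative, and
\[
b(A)\le\gamma(A)\le2(M+1)\,b(A).
\]
In particular, the additive function $\gamma$ does not increase on passing to a subquotient.
\end{lemma}
\begin{proof}
Let $\mathbb DA$ be the Verdier dual. Its restriction to $L_j$ is, up to an even shift and a twist, the dual of $A|_{L_j}$, and it becomes perverse after the shift $[j-M]$. By Artin vanishing and Deligne's weak Lefschetz theorem \cite[Appendix]{Ka}, the relative cohomology $H^*(L_j,L_{j-1};\mathbb DA)$ lies in degree $j-M$. Its dimension is therefore the $j$-th term of $\gamma(A)$. The long exact sequences give the first inequality, and the second is immediate.
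\end{proof}

\subsection{Costandard objects}
Euler characteristics control only perverse sheaves. We therefore build $H_W\delta_x$ out of perverse sheaves at Iwahori level.

Let $Y'\to Y$ classify $B$-reductions along $D$, and lift $x,y$ to $x',y'\in Y'$. Let $\Fl$ be the product of affine flag varieties which classifies modifications of $x'$ at $D$, and let $\tau:\Fl\to Y'$ be the natural map. The orbits $j_z:\Fl_z\hookrightarrow\Fl$ of the Iwahori group $I$ are affine spaces of dimension $l(z)$, indexed by the extended affine Weyl group of $G^d$. Let $\|z\|$ be the order of the pole of a modification of type $z$ in the representation $\rho$. The number of $z$ with $\|z\|\le r$ grows polynomially in $r$.

Let $\Hk_z$ be the stack of all modifications of type $z$. Both projections $p_1,p_2:\Hk_z\to Y'$ are smooth and affine of relative dimension $l(z)$.

Suppose that $\Fl_z$ carries an $I$-equivariant twisted local system $\mathcal E$ of rank one. It is then unique, and we put $\mathcal C_z=j_{z*}\mathcal E[l(z)]$. The next lemma also holds without the twist, for every $z$ and over any algebraically closed field.

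\begin{lemma}\label{perverse}
The map $\tau$ is affine on the closure of $\Fl_z$, and $\tau_!\mathcal C_z$ is perverse.
\end{lemma}
\begin{proof}
Let $E$ be a family of points of $Y'$ over an affine base. The base change of the closure of $\Fl_z$ is closed in the scheme of homomorphisms $E_{x,\rho}\to E_\rho(rD)$, for large $r$, because $G$ is closed in the space of matrices. That scheme is affine. Since $\mathcal C_z$ is perverse, Artin's theorem gives $\tau_!\mathcal C_z\in\pD^{\ge0}$.

By equivariance, $\mathcal E$ extends to $\Hk_z$. On the closure of $\Hk_z$, the map $p_1$ is locally a product and $p_2$ is proper. Hence
\[
\tau_!\mathcal C_z\cong p_{2*}(p_1^*\delta_{x'}\otimes\mathcal E)[l(z)],
\]
with the right side computed on $\Hk_z$. As $p_1$ is smooth and $p_2$ is affine, it lies in $\pD^{\le0}$.
\end{proof}

\begin{lemma}\label{devissage}
The pullback of $H_W\delta_x$ to $Y'$ is an iterated extension of shifts of sheaves $\tau_!\mathcal C_z$ with $\|z\|=O(1+|\lambda|)$. The number of terms is bounded by a polynomial in $|\lambda|$.
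\end{lemma}
\begin{proof}
By base change, this pullback is $\tau_!$ of the pullback of $\IC_W$ to $\Fl$. Filter the latter by $I$-orbits. The number of shifts of $\mathcal C_z$ which occur is the total dimension of a costalk of $\IC_W$. By duality, which replaces $\zeta$ by $\zeta^{-1}$, it suffices to bound the stalk at the torus fixed point of each $S_\mu$.

By parity, the total dimension of the stalk is the absolute value of its Euler characteristic. A regular cocharacter acts on $S_\mu$ with a single fixed point, and the sheaf is equivariant for its $n$-th power. So this Euler characteristic equals $\chi_c(S_\mu,\IC_W)$. By Theorem \ref{satake}(3), its absolute value is at most $\dim W$.
\end{proof}

\subsection{Lifting to characteristic zero}\label{lifting}
Put $\Lambda=\bZ\oplus X^*(T^d)$. The line bundle $\cL_{\det}$ and the $B$-reductions give a line bundle $\cL_\beta$ on $Y'$ for each $\beta\in\Lambda$.

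Let $S$ be the spectrum of the Witt vectors of $\bar k$, and identify an algebraic closure of its function field with $\bC$. Lift $X$, $N$ and $D$ to $S$. The stack $Y'_S$ is smooth over $S$, so $x'$ lifts to a section. Its generic fibre is again rigid.

Choose an affine \'etale neighbourhood $U$ of $y'$ in the rigid locus of $Y'_S$, and a closed embedding $U\subset\mathbb A^M_S$. We take $U$ so small that the $\cL_\beta$ are trivial on it and $\mathcal G$ is trivial on its special fibre. Put
\[
Z_z=\Fl_z\times_{Y'}U .
\]
This is a smooth affine scheme over $S$. Over either geometric point of $S$, let $Z_{z,j}\subset Z_z$ be the preimage of $L_j\setminus L_{j-1}$.

\begin{lemma}\label{lift}
With an implied constant independent of $z$, we have
\[
\gamma\bigl(\tau_!\mathcal C_z|_{U_{\bar k}}\bigr)\ll\sum_{j=0}^M\bigl|\chi(Z_{z,j,\bC})\bigr| .
\]
\end{lemma}
\begin{proof}
By \cite{La}, $j_{z*}\mathcal E$ and $j_{z!}\mathcal E$ have the same class in the Grothendieck group. By Lemmas \ref{gamma} and \ref{perverse}, the left side thus equals $\sum_j|\chi_c(Z_{z,j,\bar k},\mathcal E)|$. On $Z_z$, the sheaf $\mathcal E$ is an ordinary local system of rank one, whose order divides $n$ and so is prime to $q$. By Deligne's theorem \cite{I1}, it has the same Euler characteristics as the constant sheaf. We may therefore drop the twist.

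Let $P$ be the restriction to $U$ of the untwisted complex $\tau_!j_{z*}\Ql[l(z)]$, formed over $S$. Its formation commutes with base change, because the Bott--Samelson compactification of $\Fl_z$ has a relative normal crossings boundary. Both geometric fibres of $P$ are perverse by Lemma \ref{perverse}. We must show that $\gamma(P_{\bar k})\ll\gamma(P_\bC)$.

The map $\tau$ is also affine over $S$. By Gabber's extension of Artin's theorem to schemes over $S$ \cite{I2}, $\tau_!$ is left $t$-exact, so $P[1]\in\pD^{\ge0}(U)$. Let $i$ and $j$ be the inclusions of the special and generic fibres. Then $i^!P\in\pD^{\ge1}$, and we obtain injections
\[
P_{\bar k}\hookrightarrow\pH^0(i^*j_*j^*P)\hookrightarrow\Psi P .
\]
The bound follows from \eqref{sawin} and Lemma \ref{gamma}.
\end{proof}

\subsection{Logarithmic forms}\label{log}
Until the last step of Section \ref{counting}, we work over $\bC$.

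Fix trivializations $\vartheta_\beta$ of $\cL_\beta$ on $U$, multiplicative in $\beta$. On the affine space $\Fl_z$, the bundle $\tau^*\cL_\beta$ has a nowhere vanishing section $s_\beta$, unique up to a scalar. The ratio $f_\beta=s_\beta/\vartheta_\beta$ is an invertible function on $Z_z$. Extending $\beta\mapsto d\log f_\beta$ linearly, we get a $1$-form $\omega_\alpha$ on $Z_z$ for each $\alpha\in\Lambda\otimes\bC$.

\begin{lemma}\label{boundary}
There is a smooth projective compactification $\overline Z$ of $Z_z$, mapping to $\mathbb P^M$, whose boundary is a simple normal crossings divisor with the following property. Along every component which does not map to the hyperplane at infinity, some $f_\beta$ has nonzero order.
\end{lemma}
\begin{proof}
A reduced expression for $z$ gives the Bott--Samelson compactification $\overline{\Hk}_z$ of $\Hk_z$. Both of its projections are smooth and projective, with relative normal crossings boundary.

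Let $Y''\subset Y'$ be a quasi-compact open set containing $x'$ and the image under $p_1$ of $\overline{\Hk}_z\times_{p_2,Y'}U$. Let $\overline x\to Y''$ be a resolution of the closure of $x'$ in which the complement of $x'$ has simple normal crossings. It exists because resolution can be chosen to commute with smooth morphisms \cite[Theorems 3.35, 3.36]{Ko}. Then
\[
\overline x\times_{Y',p_1}\overline{\Hk}_z\times_{p_2,Y'}U
\]
is smooth and projective over $U$, and the complement of $Z_z$ in it has simple normal crossings. (Here smooth means smooth over $\bC$.) Complete it to $\overline Z$; the components added in this step lie over infinity. It remains to treat the components coming from the boundaries of $\overline{\Hk}_z$ and of $\overline x$.

The Picard group of $I\backslash IzI/I$ is identified with $X^*(T^d)$ through either side. Since $p_2^*\cL_{\det}\otimes p_1^*\cL_{\det}^{-1}$ comes from this stack, there are an automorphism $\beta\mapsto z\beta$ of $\Lambda$ and isomorphisms
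\begin{equation}\label{transport}
p_1^*\cL_\beta\cong p_2^*\cL_{z\beta}\quad\text{on }\Hk_z .
\end{equation}
The section $s_{z\beta}$ is the image of a nonzero vector in the fibre of $\cL_\beta$ at $x'$.

Consider first a component coming from $\overline{\Hk}_z$. The isomorphism \eqref{transport} is the composite of those for the steps of the reduced expression, and only one step degenerates along the component. The order of the isomorphism for that step is, up to sign, the degree of the relevant line bundle on the corresponding $\mathbb P^1$. This degree is nonzero for a suitable $\beta$.

Consider next a component coming from $\overline x$. We show that $\cL_\beta=\cL_{\det}$ works. Let $\cO$ be the local ring at its generic point, with fraction field $K$ and uniformizer $\varpi$. This point lies over $\Hk_z$, where \eqref{transport} is an isomorphism. On $X_{\cO}$ we have the constant bundle $E_0=E_{x,\rho}\otimes\cO$ and the vector bundle $E_1$ given by $p_1$. They are identified over $K$, compatibly with their trivializations along $N_{\cO}$.

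The two bundles differ at the generic point of the special fibre. Otherwise the identification would extend to an isomorphism of $G$-bundles on $X_\cO$, and the component would map to $x'$. Put $A_i=E_i/(E_0\cap E_1)$. Since $\rho$ takes values in $SL_m$, the sheaves $A_0$ and $A_1$ have the same length $\nu>0$ at that generic point. The order of $f_{z\beta}$ is $\pm(\chi(A_0)-\chi(A_1))$, where $\chi$ is computed with lengths over $\cO$.

The sheaves $\varpi^iA_0/\varpi^{i+1}A_0$ are quotients of $E_{x,\rho}$ over the residue field. Writing $g_X$ for the genus, we get
\[
\chi(A_0)\ge\nu\,(\mu_{\min}(E_{x,\rho})+1-g_X).
\]
The compatibility along $N$ gives $A_1\subset E_0(-N)\otimes K/\cO$. So the filtration of $A_1$ by the kernels of the $\varpi^i$ has graded pieces contained in $E_{x,\rho}(-N)$, and
\[
\chi(A_1)\le\nu\,(\mu_{\max}(E_{x,\rho})-\deg N+1-g_X).
\]
By \eqref{rigid}, $\chi(A_0)>\chi(A_1)$.
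\end{proof}

There are countably many $z$. We fix a very general flag $L_\bullet$, and then a very general pair $(\alpha,t)\in(\Lambda\otimes\bC)\times\bC$. Let $u_j$ be an affine linear function on $L_j$ with zero set $L_{j-1}$.

\begin{proposition}\label{critical}
For all $z$ and $j$, the zero scheme $\Crit_{z,j}$ of the form $\omega_\alpha+t\,d\log u_j$ on $Z_{z,j}$ is finite, of length $|\chi(Z_{z,j})|$.
\end{proposition}
\begin{proof}
By Bertini's theorem, the flag is transversal to $\overline Z$ and to its boundary strata. So the preimage of the closure of $L_j$ is a smooth compactification of $Z_{z,j}$ with normal crossings boundary. By Lemma \ref{boundary}, either $u_j$ or some $f_\beta$ has nonzero order along each boundary component. Hence all the residues of our form are nonzero.

As a section of the logarithmic cotangent bundle, the form thus has no zero on the boundary. Its zero scheme is projective and lies in the affine variety $Z_{z,j}$, so it is finite. Its length is the top Chern number of the logarithmic cotangent bundle, which is $\pm\chi(Z_{z,j})$.
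\end{proof}

\subsection{Connections}\label{connections}
Call a meromorphic connection on a point $E$ of $Y'$ \emph{admissible} if its poles are bounded by $N+D$ and its residues along $D$ lie in the given Borel subalgebras. We write a point of $Z_z$ as $(u,g)$, where $u\in U$ and $g:E_x\to E_u$ is a modification at $D$ of type $z$.

\begin{proposition}\label{schlesinger}
There is an algebraic family of admissible connections $\nabla_{u,\xi}$ on $E_u$, parametrized by $(u,\xi)\in T^*U$ and independent of $z$, with the following property. The covector $\omega_\alpha+\xi$ on $Z_z$ vanishes at $(u,g)$ if and only if $g^*\nabla_{u,\xi}$ is admissible on $x'$. This holds for points with values in any local Artinian $\bC$-algebra.
\end{proposition}
\begin{proof}
We recall two standard facts; see \cite[Chapters 16--18]{FB}. Let $\widehat{LG}$ be the determinant central extension, defined by $\rho$, of the loop group at $D$. Let $\hat\fg$ be its Lie algebra.

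First, let $\widehat Y$ classify a point of $Y$, a trivialization on the formal neighbourhood of $D$, and a nonzero vector in $\cL_{\det}$. Then $\widehat{LG}$ acts on $\widehat Y$ on the right, and $Y'=\widehat Y/(I\times\mathbb G_m)$. Sections of $\cL_\beta$ are homogeneous functions on $\widehat Y$.

Second, consider the continuous functionals on $\hat\fg$ with a given nonzero restriction to the central line. The residue pairing identifies them, equivariantly, with connections on the punctured discs at $D$. Such a functional kills the pronilpotent radical $\mathfrak i^+$ of $\operatorname{Lie}I$ if and only if the connection has at most simple poles, with residues in $\operatorname{Lie}B$.

For a point $b$ of $\widehat Y\times_{Y'}U$ above $u$, define
\[
\psi_{b,\xi}(a)=\langle\xi-d\log\vartheta_\alpha,\ b\cdot a\rangle,\qquad a\in\hat\fg .
\]
Its restriction to the central line is fixed and nonzero, since the first coordinate of $\alpha$ is nonzero. It kills $\mathfrak i^+$. So it defines a connection $\nabla_{u,\xi}$ on $E_u$ over the punctured discs, independent of $b$ and with the required behaviour at $D$.

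We claim that this connection extends to $X$. Each $a\in H^0(X\setminus D,\operatorname{ad}E_u(-N))$ has a unique lift $\hat a\in\hat\fg$ with $b\cdot\hat a=0$, and $\psi_{b,\xi}(\hat a)=0$. Choose a connection $\nabla^0$ on $E_u$ over the affine curve $X\setminus D$. The kernel of its functional gives a second lift of $a$, which is a Lie algebra homomorphism by the residue theorem.

Both lifts are restrictions of the analogous splittings for $SL_m$ without level structure. Those are defined on the perfect Lie algebra $H^0(X\setminus D,\mathfrak{sl}(E_{u,\rho}))$, so they agree. Thus $\nabla_{u,\xi}-\nabla^0$ is orthogonal to $H^0(X\setminus D,\operatorname{ad}E_u(-N))$ under the residue pairing. By Serre duality it extends to $X\setminus D$ with poles bounded by $N$. This proves the claim.

Finally, choose $b_x\in\widehat Y$ above $x'$, and write $b=b_x\hat g$ with $\hat g\in\widehat{LG}$. The tangent space of $Z_z$ at $(u,g)$ is spanned by the vectors $a\hat g$ for $a\in\mathfrak i^+$. The sections $s_\beta$ are invariant under $\mathfrak i^+$, being unique up to scalars. Hence
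\[
\langle\omega_\alpha+\xi,\ a\hat g\rangle=\psi_{b,\xi}(\Ad(\hat g^{-1})a).
\]
The functional $\psi_{b,\xi}\circ\Ad(\hat g^{-1})$ corresponds to $g^*\nabla_{u,\xi}$ in the trivialization $b_x$. It kills $\mathfrak i^+$ exactly when this connection is admissible. All of these constructions commute with base change.
\end{proof}

\subsection{Proof of Theorem \ref{growth}}\label{counting}
We first show that, for each $j$, there is a constant $C$ with
\begin{equation}\label{count}
\sum_{\|z\|\le r}\operatorname{length}\Crit_{z,j}\le C(1+r)^C\qquad\text{for all }r .
\end{equation}

Let $\Xi\subset T^*U$ consist of the pairs $(u,\xi)$ such that $u\in U\cap(L_j\setminus L_{j-1})$ and $\xi$ restricts to $t\,d\log u_j$ on this smooth subvariety. By transversality, $\Crit_{z,j}$ is the scheme of triples $(u,g,\xi)$ with $(u,\xi)\in\Xi$ and $\omega_\alpha+\xi=0$ at $(u,g)$.

Fix a point $o$ of the affine curve $X'=X\setminus(N\cup D)$. Let $\cT$ be the variety of tuples $(u,\xi,\nabla',g_o)$, where $(u,\xi)\in\Xi$, $\nabla'$ is an admissible connection on $x'$, and $g_o$ is an isomorphism between the fibres of $E_x$ and $E_u$ at $o$. This variety is affine and independent of $z$ and $r$. Fix a closed embedding $\cT\subset\mathbb A^{M'}$.

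Over $\cT$, consider the equations
\begin{equation}\label{linear}
\nabla_{u,\xi}\circ g=g\circ\nabla',\qquad g|_N=1,\qquad g(o)=g_o
\end{equation}
for an unknown homomorphism $g:E_{x,\rho}\to E_{u,\rho}(rD)$. They are affine linear in $g$. They have at most one solution, because a horizontal section vanishing at $o$ is zero. So they are solvable exactly over a closed subscheme $\cT_r\subset\cT$.

By Proposition \ref{schlesinger}, the map $(u,g,\xi)\mapsto(u,\xi,g^*\nabla_{u,\xi},g(o))$ is a monomorphism
\[
\coprod_{\|z\|\le r}\Crit_{z,j}\longrightarrow\cT_r .
\]
It is surjective on $\bC$-points. Indeed, a horizontal $g$ which respects the $G$-structures at $o$ respects them on all of $X\setminus D$. It is thus a modification of some type $z$ with $\|z\|\le r$, and Proposition \ref{schlesinger} applies. Hence $\cT_r$ is finite, and its length bounds the left side of \eqref{count}.

We now bound the degrees of the equations of $\cT_r$. Let $\mathcal V=\mathcal{H}om(E_{x,\rho},E_{u,\rho})$, a vector bundle on $X\times\cT$. Dualizing a presentation of $\mathcal V^*$, we write $\mathcal V$ as the kernel of a map
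\[
\mathcal V_0\boxtimes\cO_\cT\to\mathcal V_1\boxtimes\cO_\cT,
\]
compatibly with base change, where $\mathcal V_0,\mathcal V_1$ are vector bundles on $X$. Over the affine scheme $X'\times\cT$, the subbundle $\mathcal V$ is a direct summand. So its connection extends there to a differential operator on $\mathcal V_0$ with coefficients in $\cO(\cT)$. None of these choices depends on $r$.

Together with the condition that $g$ lie in $\mathcal V(rD)$, the equations \eqref{linear} now form a linear system in the $O(1+r)$ coordinates of $g\in H^0(X,\mathcal V_0(rD))$. Its coefficients lie in a fixed finite-dimensional subspace of $\cO(\cT)$, and its matrix is injective at every point. Thus $\cT_r$ is cut out in $\cT$ by minors of the augmented matrix, which have degree $O(1+r)$. By B\'ezout's theorem, the finite scheme $\cT_r$ has length $O((1+r)^{M'})$. This proves \eqref{count}.

We return to $\bar k$. By \eqref{count}, Proposition \ref{critical} and Lemma \ref{lift}, the number $\gamma(\tau_!\mathcal C_z|_U)$ is bounded by a polynomial in $\|z\|$. By Lemmas \ref{gamma}, \ref{perverse} and \ref{devissage}, the sum of $\gamma$ over the perverse cohomology sheaves of the pullback of $H_W\delta_x$ to $U$ is bounded by a polynomial in $|\lambda|$. Since $U\to Y$ is smooth and its image contains $y$, the theorem follows from \eqref{sawin}.\qed

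\section{Main results}

\subsection{Bounds for Hecke eigenvalues}
Let $v,w$ be closed points of $X^\circ$, possibly equal. The algebras $\mathcal H_v$ and $\mathcal H_w$ act by commuting bounded normal operators on the $K_vK_w$-fixed vectors of $L^2_\zeta$. Their joint spectrum consists of pairs $(s_v,s_w)$ of semisimple classes in $\check G$.

\begin{proposition}\label{bound}
Let $(s_v,s_w)$ lie in the joint spectrum. Let $V$ be a self-dual representation of $\check G$, and suppose that $s_v$ and $a$ satisfy \eqref{hyp}. Then every eigenvalue of $s_w$ on $V$ has absolute value at most $q_w^{a/2}$.
\end{proposition}
\begin{proof}
Let $T_\kappa\in\mathcal H_v$ be given by Proposition \ref{annihilator} for $s_v$. All other Hecke operators below are taken at $w$, whose degree we denote by $d$.

Let $f\in L^2_\zeta$ be locally constant, compactly supported and $K_vK_w$-fixed. Put $\varphi=T_\kappa^*T_\kappa f$. The supports of $f$ and $\varphi$ involve only finitely many $G$-bundles. So we can choose $N$, disjoint from $v$ and $w$, such that $f$ and $\varphi$ have level $N$ and are supported on rigid points. Then $f$ is a linear combination of the trace functions of sheaves $\delta_x$ with $x\in Y(k)$ rigid. Moreover, $\varphi$ is orthogonal to the trace function of every Weil sheaf in $\cS_{a+1}$.

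Let $r\geq1$, let $V_\lambda$ be a summand of $V^{\otimes r}$, and put $W=V_\lambda^{\boxtimes d}$. By Corollary \ref{iterate}, the trace function of $\pH^i(H_W\delta_x)$ is orthogonal to $\varphi$ for $i>rda$. The complex $H_W\delta_x$ has weights $\le0$, so $\pH^i(H_W\delta_x)$ has weights $\le i$ \cite[5.4.1]{BBD}. Its stalks at rigid points lie in degrees $\le0$. Hence their Frobenius eigenvalues have absolute value at most $q^{i/2}$. Theorem \ref{growth} now gives
\begin{equation}\label{coefficient}
|\langle T_{\chi_\lambda}f,\varphi\rangle|\le Cr^Cq_w^{ra/2},
\end{equation}
with $C$ independent of $r$ and $\lambda$.

Put $\psi_r(s)=\tr(s^r,V)$. This is the trace of $s$ composed with a cyclic permutation on $V^{\otimes r}$. So it is a linear combination of the $\chi_\lambda$ with $V_\lambda\subset V^{\otimes r}$. By Weyl's character formula, the absolute values of the coefficients sum to at most $\dim V$. By \eqref{adjoint}, $T_{\psi_r}^*T_{\psi_r}$ is then a linear combination of the $T_{\chi_\lambda}$ with $V_\lambda\subset V^{\otimes2r}$, and the sum of the absolute values of its coefficients grows polynomially. After enlarging $C$, we deduce from \eqref{coefficient} that
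\[
\int|\kappa(s_v')|^2\,|\psi_r(s_w')|^2\,dm_f(s_v',s_w')=\|T_{\psi_r}T_\kappa f\|^2\le Cr^Cq_w^{ra},
\]
where $m_f$ is the spectral measure of $f$.

Let $\theta>q_w^{a/2}$. Then $\sum_r|\psi_r(s_w')|^2\theta^{-2r}$ converges for $m_f$-almost every point with $\kappa(s'_v)\neq0$. At such a point, the eigenvalues of $s_w'$ on $V$ have absolute value at most $\theta$. The supports of the measures $m_f$ have dense union in the joint spectrum. By continuity, the same bound holds at every point of the joint spectrum where $\kappa\neq0$, in particular at $(s_v,s_w)$.
\end{proof}

\subsection{The Arthur--Ramanujan conjecture for $\widetilde G$}
Fix the trace form of a faithful representation of $\check G$. It gives a Euclidean norm on the real span of the cocharacters, and a dual norm on the weights.

\begin{theorem}\label{main}
Let $\pi$ be an irreducible unitary representation of $\widetilde G$ which is weakly contained in $L^2_\zeta$. There is a unique nilpotent orbit $\bO\subset\check\fg$ such that the Satake parameter $s_v$ of $\pi$ is of Arthur type $\bO$ at every place $v$ where $\pi$ is unramified.
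\end{theorem}
\begin{proof}
By weak containment, $(s_v,s_w)$ lies in the joint spectrum for any two unramified places $v,w$.

Fix $v$. Every solution $e$ of $\Ad(s_v)e=q_ve$ is nilpotent. Choose a solution whose neutral element $h$ has the largest norm. By \cite[2.4]{KL}, we can choose the triple $(e,h,f)$ so that $s_v=s_0q_v^{h/2}$, with $s_0$ semisimple and centralizing the triple.

Write the polar decomposition of $s_0$ as $s_cq_v^{\nu_0}$, with $s_c$ compact, and put $\nu=h/2+\nu_0$. Since $\nu_0$ centralizes the triple, it is orthogonal to $h=[e,f]$. Thus
\begin{equation}\label{pythagoras}
|\nu|^2=|h/2|^2+|\nu_0|^2 .
\end{equation}

For a dominant weight $\lambda$, take $V=V_\lambda\oplus V_\lambda^*$. The neutral element of any solution has weights at most $|h||\lambda|$ on $V$. So \eqref{hyp} holds with $a=\lfloor|h||\lambda|\rfloor$. After conjugating $\nu$ to be dominant, Proposition \ref{bound} with $w=v$ gives
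\[
\langle\nu,\lambda\rangle\le|h/2|\,|\lambda| .
\]
The rays through dominant weights are dense in the dominant cone, so $|\nu|\le|h/2|$. By \eqref{pythagoras}, $\nu_0=0$. Hence $s_v$ has the form \eqref{type}.

Let $h_v$ be the dominant conjugate of $h$. It is determined by $s_v$, and it determines the orbit. It remains to show that $h_v=h_w$. Every solution of $\Ad(s_v)e=q_ve$ has weight $2$ for $h$, and the weights of $h$ on $V$ lie between $\pm\langle h_v,\lambda\rangle$. So \eqref{hyp} holds with $a=\langle h_v,\lambda\rangle$. Proposition \ref{bound} gives $\langle h_w,\lambda\rangle\le\langle h_v,\lambda\rangle$ for every dominant $\lambda$. Exchanging $v$ and $w$ gives equality.
\end{proof}

\begin{corollary}\label{tempered}
In Theorem \ref{main}, suppose that $q_v$ is not an eigenvalue of $\Ad(s_v)$ at one unramified place $v$. This holds, for instance, if $s_v$ is compact. Then $s_w$ is compact at every unramified place $w$.
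\end{corollary}
\begin{proof}
An element of the form \eqref{type} multiplies $e$ by $q_v$. So $e=0$, and $\bO$ is the zero orbit.
\end{proof}

\begin{example}
For the $n$-fold metaplectic cover of $SL_2$, the group $\check G$ is $SL_2$ if $n$ is even and $PGL_2$ if $n$ is odd \cite{FL}. There are two nilpotent orbits. A genuine cuspidal representation of any level is therefore either tempered at all unramified places, or has the exponent of the theta representation at all of them.
\end{example}

\end{document}
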